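\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}

\title{Blow-up of the Critical Norm for the Focusing Nonlinear
Schr\"odinger Equation without Symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the scale invariant Lebesgue norm, and hence the critical
Sobolev norm, is unbounded for every $H^1$ solution of the focusing
nonlinear Schr\"odinger equation that blows up in finite time. The result
holds in all dimensions and for all powers strictly between the mass
critical and the energy critical ones. No symmetry, finite variance or
blow-up rate is assumed. For the 3D cubic equation, it says that a solution
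bounded in $L^3$ cannot become singular. The proof is quantitative: the
growth of the kinetic energy is bounded by a double exponential of a power
of the critical norm.
\end{abstract}

\section{Introduction.}

The subject of this paper is the focusing nonlinear Schr\"odinger equation
in $\R^d$, $d\ge1$:
\begin{equation}\label{nls}
\left\{\begin{array}{l}
 iu_t+\Delta u+|u|^{p-1}u=0,\\[1mm]
 u|_{t=0}=u_0\in H^1(\R^d).
\end{array}\right.
\end{equation}
We set
\begin{equation}\label{range}
 s=\frac d2-\frac2{p-1},\qquad q=\frac{d(p-1)}2,
 \qquad\mbox{and assume}\quad 0<s<1 .
\end{equation}
Equivalently, $2<q<p+1$. The scaling of (\ref{nls}) preserves the norms of
$\dot H^s$ and $L^q$, and $\dot H^s\subset L^q$. The main physical example
is $d=p=3$, where $s=1/2$ and $q=3$.

Solutions of (\ref{nls}) can blow up in finite time \cite{Glassey}, and then
$\|\nabla u(t)\|_{L^2}\to\infty$. The critical local theory of Cazenave and
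Weissler \cite{CW} leaves open whether the critical norm must also become
unbounded, because the time of existence depends on the profile of the data
and not only on its norm. For $s=0$ the answer is negative, since the mass
is conserved. For $0<s<1$ and $d\ge3$, Merle and Rapha\"el \cite{MR} gave a
positive answer for \emph{radial} solutions, with the lower bound
$\|u(t)\|_{L^q}\ge|\log(T-t)|^{c}$. Symmetry enters their localized virial
identity, as it does in \cite{OT}, to make the nonlinearity negligible far
from the origin. Cardoso and Farah \cite{CF} treated nonradial solutions of
the equation with nonlinearity $|x|^{-b}|u|^{p-1}u$, $b>0$, where the
decaying coefficient plays the same role. To our knowledge, the question has
remained open for general solutions of (\ref{nls}), even for $d=p=3$ and the
$\dot H^{1/2}$ norm. The corresponding theorem for the 3D Navier-Stokes
equations is due to Escauriaza, Seregin and \v{S}ver\'ak \cite{ESS}, and was
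made quantitative by Tao \cite{Tao}.

Here we answer the question in the whole range (\ref{range}). We show that
every solution which blows up at a finite time $T$ satisfies
\[
 \sup_{0\le t'\le t}\|u(t')\|_{L^q}\ge
 \Big(\log\log\frac1{T-t}\Big)^{c}
\]
for $t$ close to $T$, where $c=c(d,p)>0$.

In outline, our proof resembles the dynamic rescaling scheme by which Hou and Li \cite{HL} excluded
locally self-similar blow-up for the Navier-Stokes equations. They rescale
the solution near the singular time and assume that it converges to a
profile. A Liouville theorem shows that the profile vanishes. The rescaled
solution is therefore small at one instant, and the theory of small
solutions gives regularity in the original variables. In our setting the
rescaled solution is
\begin{equation}\label{resc}
 U_\ell(y,\tau)=\ell^{\frac2{p-1}}\,u(\ell y,\,t_0+\ell^2\tau),
 \qquad \tau\le0 .
\end{equation}
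If $u(t_0)$ is bounded in $L^q$, then $U_\ell(\cdot,0)$ is locally
negligible for most $\ell$. By local conservation of mass, a rescaled
solution with negligible final value and bounded kinetic energy is small at
an earlier time. This is our substitute for the Liouville theorem. This use
of the mass and the counting of scales come from \cite{MR}; see also
\cite{Tao}.

The main task is to prove, rather than assume, that the kinetic energy of
$U_\ell$ is bounded on average in time. Without symmetry, the solution may
concentrate at many points which move rapidly, so a virial weight centered
at a fixed point is of no use. Let $E$ be the energy and
$\mu=\frac{p-1}{2(p+1)}$. For a general weight $a$, the main terms of the
virial identity are
\begin{equation}\label{heur}
 \int D^2a(\nabla u,\nabla\bar u)-\mu\int|u|^{p+1}\Delta a .
\end{equation}
Since $\mu(d-2s)=\frac2{p+1}$, this is at most $2E$ provided that
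$D^2a\le I$ everywhere and $\Delta a\ge d-2s$ where the potential energy is
located. We let the solution choose the weight:
\[
 a=-R^2\log\big(\mbox{an average of $1+|u|^2$ at scale $R$}\big).
\]
For a Gaussian average, $D^2a\le I$ is the Euclidean case of the inequality
of Li, Yau and Hamilton \cite{LY,Ham}. Moreover, $\Delta a$ is bounded below
by the rate at which the average decays as $R$ increases. At a point of
concentration, the $L^q$ bound forces this rate to be essentially at least
$d-2s$ on average over $\log R$. This is exactly the borderline value in
(\ref{heur}). A strictly negative term is then gained from the fact that a
concentrated solution has kinetic energy in every direction. Weights which
depend linearly on $|u|^2$ are familiar from the interaction Morawetz
inequality \cite{CKSTT}, and averages over $\log R$ are used in \cite{DM}.
We have not seen the logarithmic weight used for (\ref{nls}) before.

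Two comments on the scope of the result are in order. First, our lower bound
concerns the running supremum of the norm. As in \cite{ESS}, we obtain
$\limsup_{t\to T}\|u(t)\|_{L^q}=\infty$, and we do not prove that the full
limit is infinite. For radial solutions the bound of \cite{MR} is stronger.
Secondly, the method also applies to solutions with $E\le0$ that exist for
all positive times, should there be any. For negative energy, such solutions
are known to be unbounded in $H^1$ \cite{HR,DWZ}. We show that the running
supremum of their critical norm grows at least like a power of $\log t$.

Section 2 contains the statement of the theorem and its proof, in four
subsections. Three technical lemmas are proved in the appendices.

\section{The main result and its proof.}

\begin{thm}\label{main}
Let $d\ge1$ and assume (\ref{range}). Let $u$ be the solution of (\ref{nls})
with $0\ne u_0\in H^1(\R^d)$, let $[0,T)$ be its maximal forward interval of
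existence, and put
\[
 A(t)=\max\Big\{2,\ \sup_{0\le t'\le t}\|u(t')\|_{L^q}\Big\}.
\]
There are constants $C,c>0$, depending only on $d$ and $p$, such that
\begin{equation}\label{apriori}
 \|\nabla u(t)\|_{L^2}\le\exp\exp\big(A(t)^C\big)\,\|\nabla u_0\|_{L^2},
 \qquad 0\le t<T .
\end{equation}
If $T<\infty$, then $A(t)\ge(\log\log\frac1{T-t})^c$ for $t$ near $T$. In
particular,
\[
 \limsup_{t\to T}\|u(t)\|_{L^q}=\limsup_{t\to T}\|u(t)\|_{\dot H^s}=\infty .
\]
If $T=\infty$ and $E(u_0)\le0$, then $A(t)\ge(\log t)^c$ for large $t$.
\end{thm}

We first recall some standard facts; see \cite{Caz}. We write $\|\cdot\|_m$
for the norm of $L^m(\R^d)$. Problem (\ref{nls}) has a unique maximal
solution in $C([0,T);H^1)$, and $\|\nabla u(t)\|_2\to\infty$ as $t\to T$ if
$T<\infty$. The mass $\|u\|_2^2$ and the energy
\[
 E=\tfrac12k-\tfrac1{p+1}V,\qquad
 k=\|\nabla u\|_2^2,\quad V=\|u\|_{p+1}^{p+1},
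\]
are conserved. Put $\rho=|u|^2$, $j=\mathrm{Im}(\bar u\nabla u)$ and
$\mathcal K=\mathrm{Re}(\nabla\bar u\otimes\nabla u)$. In the sense of
distributions,
\begin{equation}\label{laws}
 \rho_t=-2\dv j,\qquad
 j_t=-2\dv\Big(\mathcal K-\tfrac14D^2\rho-\mu|u|^{p+1}I\Big),
 \qquad \mu=\frac{p-1}{2(p+1)} .
\end{equation}
Let $\kappa=1-\frac q{p+1}\in(0,1)$, and let $\varphi_h\ge0$ be a standard
mollifier supported in $\{|x|\le h\}$. The Gagliardo-Nirenberg inequalities
give
\begin{equation}\label{GN}
 \|F\|_{p+1}\le C\|F\|_2^{\kappa}\|\nabla F\|_2^{1-\kappa},\qquad
 \|F\|_{p+1}^{p+1}\le C\|F\|_q^{p-1}\|\nabla F\|_2^2,
\end{equation}
and the first of them implies
\begin{equation}\label{moll}
 \|F-\varphi_h*F\|_{p+1}\le Ch^\kappa\|\nabla F\|_2 .
\end{equation}

The letters $C$ and $c$, with or without subscripts, denote positive
constants depending only on $d$ and $p$. Those without subscripts may change
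from line to line, and $X\approx Y$ means $cY\le X\le CY$. We always have
$A\ge2$ and $0<\eps\le1/2$, so constant factors can be absorbed in $A^C$ or
$\eps^{-C}$. A solution always means a nonzero solution that is continuous
in time with values in $H^1$.

\vspace{0.2in}
\noindent{\bf Proof of Theorem \ref{main}.}

The first step sets up the rescaling and states the key estimate. The second
and third steps prove that estimate. The last step shows that the rescaled
solution becomes small.

\subsection{Dynamic rescaling and short time stability.}

Define the size and the length scale of a solution by
\[
 N(t)=k(t)+V(t),\qquad \lambda(t)=N(t)^{-\frac1{2-2s}} .
\]
Under the rescaling (\ref{resc}), the equation and the $L^q$ norm are
unchanged, $k$, $V$, $N$ and $E$ are multiplied by $\ell^{2-2s}$, and
$\lambda$ is divided by $\ell$. We note that
\begin{equation}\label{NE}
 |E|\le N\le 2E+2V .
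\end{equation}

\begin{lemma}\label{stab}
There is $c_0>0$ such that, if $u$ is a solution on an interval containing
$t$ and $t'$, and $|t-t'|\le c_0\lambda(t)^2$, then $N(t')\le CN(t)$.
\end{lemma}

\begin{proof}
By rescaling, assume that $t=0$ and $N(0)=1$. Then $|E|\le1$ and
$\|u(0)\|_{p+1}\le1$. On any interval around $0$ on which
$\|u\|_{p+1}\le2$, we have $N\le C$ by (\ref{NE}). On such an interval, the
equation and Young's inequality give
\[
 \|\partial_t(\varphi_h*u)\|_{p+1}
 \le C(h)\big(\|\nabla u\|_2+\|u\|_{p+1}^p\big)\le C(h).
\]
By (\ref{moll}), $\|u(t')-u(0)\|_{p+1}\le Ch^\kappa+C(h)|t'|$. Choose $h$,
and then $c_0$, so that this is at most $1/2$ for $|t'|\le c_0$. The lemma
follows by continuity.
\end{proof}

The key estimate is the following. When applied to $U_\ell$, it says that the
kinetic energy grows at most at the self-similar rate.

\begin{lemma}\label{key}
Let $u$ be a solution on $[-2,2]$ with $E\le1$ and $\|u(t)\|_q\le A$ for all
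$t$. Then
\[
 \int_{-1}^1N(t)\,dt\le\exp(A^C).
\]
\end{lemma}

Until the end of Section 2.3, $u$ is as in Lemma \ref{key}. We need a
Lipschitz version of its length scale. Define $r(t)>0$ by
\[
 r(t)^2=\min\Big\{1,\ \inf_{|t'|\le2}\big(\lambda(t')^2+|t-t'|\big)\Big\}.
\]
By Lemma \ref{stab}, for each $t'$ either $|t-t'|>c_0\lambda(t)^2$ or
$\lambda(t')\ge c\lambda(t)$. Hence
\begin{equation}\label{r}
 r\approx\min\{1,\lambda\},\qquad |(r^2)'|\le1\quad\mbox{a.e.}
\end{equation}

\subsection{A virial identity with a weight built from the solution.}

Let
\[
 G_R(x)=(2\pi R^2)^{-\frac d2}e^{-\frac{|x|^2}{2R^2}},\qquad
 P_h(x)=\frac{c_d\,h}{(h^2+|x|^2)^{\frac{d+1}2}}
\]
be the Gauss and Poisson kernels, both with integral one. Recall that
$R\partial_RG_R=R^2\Delta G_R$ and $P_h*P_{h'}=P_{h+h'}$. We fix
$\eps\in(0,1/2]$, to be chosen in terms of $A$, and write
\[
 F^\flat=P_{\eps R}*F,\qquad F^\sharp=G_R*F^\flat .
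\]
The purpose of the Poisson factor is to make all averages at scale $R$
comparable. Indeed, with $\langle y\rangle=(1+|y|^2)^{1/2}$, the formula for
$P_h$ gives
\begin{equation}\label{ker1}
 \eps^CP_R\le P_h\le\eps^{-C}P_R\quad(\eps R/2\le h\le R),\qquad
 P_R(x+y)\le C\langle y/R\rangle^{d+1}P_R(x).
\end{equation}
The last inequality implies
\begin{equation}\label{ker2}
 G_R*P_R\ge cP_R,\qquad R^m|\nabla^mG_R|*P_R\le CP_R\quad(0\le m\le3).
\end{equation}
Thus, for $F\ge0$, the functions $F^\flat$, $F^\sharp$ and $P_R*F$ agree
pointwise up to factors $\eps^{-C}$, and
\begin{equation}\label{ker3}
 R^m|\nabla^mF^\sharp|\le\eps^{-C}F^\sharp\qquad(0\le m\le3).
\end{equation}

We now define
\begin{equation}\label{weight}
 \varrho=1+\rho,\qquad a=-R^2\log\varrho^\sharp,\qquad
 M_R(t)=\int j^\flat\cdot\nabla a\,dx,
\end{equation}
and
\[
 B=I-D^2a,\qquad b_R=(\tr B)^\flat=d-(\Delta a)^\flat .
\]
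The function $e^{|x|^2/2R^2}\varrho^\sharp(x)$ is the Laplace transform of a
positive measure, so its logarithm is convex. This says that $B\ge0$.
Together with (\ref{ker3}), we have
\begin{equation}\label{abounds}
 0\le B\le\eps^{-C}I,\qquad 0\le b_R\le\eps^{-C},\qquad
 |\nabla a|\le\eps^{-C}R .
\end{equation}

The next two lemmas concern a fixed time. They are proved in Appendices I
and II. The first bounds the average of $b_R$ over scales.

\begin{lemma}\label{trace}
For $0<r<1$ and $x\in\R^d$,
\[
 \int_r^1b_R(x)\,\frac{dR}R\le(d+C\sqrt\eps)\log\frac1r
 -\log\big(1+P_r*\rho(x)\big)+C\log\frac A\eps .
\]
\end{lemma}

The second says that the averaged velocity is almost constant at scale $R$,
for most $R$. Put $J=\bar u\nabla u=\frac12\nabla\rho+ij$. By the
Cauchy-Schwarz inequality,
\begin{equation}\label{CS}
 \int\frac{|J^\flat|^2}{\rho^\flat}\le k,\qquad
 \int\frac{|J^\sharp|^2}{\rho^\sharp}\le k .
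\end{equation}

\begin{lemma}\label{square}
Let $W=J^\sharp/\varrho^\sharp$. There are functions $D_R(x)\ge0$ such that
\[
 \Big|W-\frac{J^\flat}{\varrho^\flat}\Big|+R|\nabla W|+R^2|\nabla^2W|
 \le\eps^{-C}\Big(\frac{D_R}{\varrho^\flat}\Big)^{1/2},
\]
\[
 \|D_R\|_1\le k,\qquad \int_0^\infty\|D_R\|_1\,\frac{dR}R\le k .
\]
\end{lemma}

We can now estimate $M_R$ and its time derivative. We write $f=|u|$.

\begin{lemma}\label{virial}
We have
\begin{equation}\label{Msize}
 |M_R|\le\eps^{-C}\min\big\{R^2N,\ A\,(R^2N)^{1-1/q}\big\}
\end{equation}
and
\begin{equation}\label{Mdot}
 \tfrac12\partial_tM_R\le k-\mu\int(d-b_R)f^{p+1}
 -\int B:(\nabla f\otimes\nabla f)^\flat
 +\eps^{-C}\big(k\|D_R\|_1\big)^{1/2}.
\end{equation}
\end{lemma}

\begin{proof}
By (\ref{CS}) and $\rho^\flat\le\eps^{-C}\varrho^\sharp$,
\[
 M_R^2\le k\int\rho^\flat|\nabla a|^2\le\eps^{-C}kR^4X,\qquad
 X=\int\frac{|\nabla\rho^\sharp|^2}{1+\rho^\sharp}.
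\]
Since $|\nabla\rho^\sharp|\le2|J^\sharp|$, (\ref{CS}) gives $X\le4k$. This is
the first bound in (\ref{Msize}). For $\theta>0$, use (\ref{CS}) where
$\rho^\sharp\le\theta$, and (\ref{ker3}) where $\rho^\sharp>\theta$. Since
$\|\rho^\sharp\|_{q/2}\le A^2$, we get
\[
 X\le4\theta k+\eps^{-C}R^{-2}\int_{\{\rho^\sharp>\theta\}}\rho^\sharp
 \le4\theta N+\eps^{-C}R^{-2}\theta^{1-q/2}A^q .
\]
The choice $\theta=A^2(R^2N)^{-2/q}$ gives the second bound.

The densities $\rho$, $j$, $\mathcal K$ and $f^{p+1}$ are continuous in time
with values in $L^1$. By (\ref{laws}), $j^\flat$ is $C^1$ in time with values
in $L^1$, and $\nabla a$ is $C^1$ in time with values in $L^\infty$. Thus
$M_R$ and $\partial_tM_R$ are continuous in $(R,t)$, and
\begin{equation}\label{id}
 \tfrac12\partial_tM_R=\int\mathcal K^\flat:D^2a-\mu\int(d-b_R)f^{p+1}
 +\tfrac14\int\nabla\rho^\flat\cdot\nabla\Delta a
 +\tfrac12\int j^\flat\cdot\nabla a_t .
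\end{equation}
Write $W=\frac12\nabla\log\varrho^\sharp+iv$, where
$v=j^\sharp/\varrho^\sharp$. Then
$\nabla\Delta a=-2R^2\Delta\,\mathrm{Re}\,W$. Also, by (\ref{laws}),
$\frac12a_t=R^2\dv v-v\cdot\nabla a$, so that
\[
 \tfrac12\nabla a_t=R^2\nabla\dv v-\sum_m\partial_ma\,\nabla v_m-D^2a\,v .
\]
Lemma \ref{square} and (\ref{abounds}) therefore give
\[
 |\nabla\Delta a|+
 \Big|\tfrac12\nabla a_t+D^2a\,\frac{j^\flat}{\varrho^\flat}\Big|
 \le\eps^{-C}\Big(\frac{D_R}{\varrho^\flat}\Big)^{1/2}.
\]
We insert this in (\ref{id}) and use (\ref{CS}). With
$\Pi=\mathcal K^\flat-j^\flat\otimes j^\flat/\varrho^\flat$, we obtain
\[
 \tfrac12\partial_tM_R\le\int\Pi:D^2a-\mu\int(d-b_R)f^{p+1}
 +\eps^{-C}\big(k\|D_R\|_1\big)^{1/2}.
\]
Almost everywhere, $\mathcal K=\nabla f\otimes\nabla f+j\otimes j/\rho$,
where the last term is taken to be zero on $\{u=0\}$. By the Cauchy-Schwarz
inequality,
$(j\otimes j/\rho)^\flat\ge j^\flat\otimes j^\flat/\varrho^\flat$ as
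quadratic forms. Hence $\Pi\ge(\nabla f\otimes\nabla f)^\flat$. Since
$B\ge0$,
\[
 \Pi:D^2a=\tr\Pi-B:\Pi
 \le(|\nabla u|^2)^\flat-B:(\nabla f\otimes\nabla f)^\flat .
\]
Integration gives (\ref{Mdot}).
\end{proof}

\subsection{Averaging over scales and the self-similar bound.}

Here we prove Lemma \ref{key}. We need some information on the shape of
$f=|u(t)|$ at times when $N$ is large. It is proved in Appendix III.

\begin{lemma}\label{shape}
Fix a time at which $N\ge4$, and let $r=r(t)$.
\begin{enumerate}
\item[(a)] For $0<\eta\le1/2$ there is a measurable set $Z$ such that
\[
 \int_{\R^d\setminus Z}f^{p+1}\le\eta N,\qquad
 P_r*\rho\ge(\eta/A)^C\,r^{2s-d}\quad\mbox{on }Z .
\]
\item[(b)] There are a number $\omega\in[1,A^C]$, depending only on $A,d,p$,
and a truncation $g=(f-f_*)_+$ at a constant level $f_*>0$, such that with
$L=\omega r$,
\[
 |\{g>0\}|\le L^d,\qquad L^{-2}g^2\le f^{p+1},\qquad
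 c\,r^2N\le\|g\|_2^2\le A^Cr^2N .
\]
\item[(c)] There is $c_1\in(0,\mu]$ such that, for all unit vectors $e$, all
$n\ge1$ and all $R>0$, we have at every point
\[
 (|\partial_eg|^2)^\flat\ge
 \big(c_1n^{2-2d}L^{-2}-C(\eps R)^{-2}\big)(g^2)^\flat
 -n^{-2d}(|\nabla g|^2)^\flat .
\]
\end{enumerate}
\end{lemma}

Define
\[
 \Lambda(t)=\log\frac1{r(t)},\qquad M(t)=\int_{r(t)}^1M_R(t)\,\frac{dR}R .
\]
The function $M$ is Lipschitz. By (\ref{Msize}) and (\ref{r}),
\begin{equation}\label{M}
 |M|\le\eps^{-C}AN^{1-1/q},\qquad
 M'\le\int_r^1\partial_tM_R\,\frac{dR}R+\eps^{-C}N\quad\mbox{a.e.}
\end{equation}

We first consider a time at which $\Lambda\ge\Lambda_0$, where $\Lambda_0$ is
a large number to be chosen. By (\ref{r}), $N\approx e^{(2-2s)\Lambda}$, so
Lemma \ref{shape} applies. Put
\[
 \beta(x)=\frac1\Lambda\int_r^1b_R(x)\,\frac{dR}R\ge0,\qquad
 \gamma=c_1n^{2-2d}L^{-2}.
\]
We have $\nabla f\otimes\nabla f\ge\nabla g\otimes\nabla g$. At each point,
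we apply Lemma \ref{shape}(c) to an orthonormal basis of eigenvectors of
$B\ge0$. Since convolution with $P_{\eps R}$ is symmetric, we get
\[
 \int B:(\nabla f\otimes\nabla f)^\flat\ge
 \int b_R\big(\gamma g^2-n^{-2d}|\nabla g|^2\big)
 -\eps^{-C}R^{-2}\|g\|_2^2 .
\]
We insert this in (\ref{Mdot}) and average over $R$. By Lemmas \ref{square}
and \ref{shape}(b),
\[
 \int_r^1\big(k\|D_R\|_1\big)^{1/2}\frac{dR}R\le\Lambda^{1/2}N,\qquad
 \int_r^1R^{-2}\|g\|_2^2\,\frac{dR}R\le A^CN .
\]
Thus (\ref{M}) yields
\begin{equation}\label{avg}
 \frac{M'}{2\Lambda}\le k-\mu dV+\int\beta\,(\mu f^{p+1}-\gamma g^2)
 +n^{-2d}\int\beta|\nabla g|^2+\Big(\frac A\eps\Big)^C\Lambda^{-1/2}N .
\end{equation}

Let $0<\eta\le1/2$, and let $Z$ be the set in Lemma \ref{shape}(a). Suppose
that
\begin{equation}\label{cond}
 \eps=c\,\eta^2,\qquad \Lambda_0\ge C\eta^{-1}\log(A/\eta),
\end{equation}
with $c$ small and $C$ large. Then Lemma \ref{trace} shows that
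\[
 \beta\le2s+\eta\quad\mbox{on }Z,\qquad \beta\le d+1\quad\mbox{on }\R^d .
\]
Since $c_1\le\mu$, Lemma \ref{shape}(b) gives
$0\le\mu f^{p+1}-\gamma g^2\le\mu f^{p+1}$. Therefore
\[
 \int\beta\,(\mu f^{p+1}-\gamma g^2)\le2s\mu V-2s\gamma\|g\|_2^2+C\eta N .
\]
Now $k-\mu(d-2s)V=2E\le2$, and
$2s\gamma\|g\|_2^2\ge c_2n^{2-2d}\omega^{-2}N$. So (\ref{avg}) becomes
\begin{equation}\label{avg2}
 \frac{M'}{2\Lambda}\le2-n^{-2d}\big(c_2n^2\omega^{-2}-d-1\big)N
 +C\eta N+\Big(\frac A\eps\Big)^C\Lambda^{-1/2}N .
\end{equation}

We choose the parameters in the following order. First take $n=C\omega\ge1$
so that $c_2n^2\omega^{-2}\ge d+5$, and put $\delta=n^{-2d}\ge A^{-C}$. Next
take $\eta=c\delta$ so that the third term in (\ref{avg2}) is at most
$\delta N$, and define $\eps$ by (\ref{cond}). Then $\eps\ge A^{-C}$. None of
these numbers depends on $t$. Finally, take $\Lambda_0=A^C\ge1/\delta$ so
large that (\ref{cond}) holds, and that the first and the last terms in
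(\ref{avg2}) are each at most $\delta N$ when $\Lambda\ge\Lambda_0$. We
conclude that
\[
 M'\le-2\Lambda\delta N\le-N\qquad\mbox{a.e. on }\{\Lambda\ge\Lambda_0\}.
\]

At the remaining times, $N\le\exp(A^C)$ by (\ref{r}). From (\ref{Mdot}),
(\ref{abounds}) and Lemma \ref{square} we have $\partial_tM_R\le A^CN$. So
$M'\le\exp(A^C)$ at those times, by (\ref{M}). Altogether,
\[
 M'\le-N+\exp(A^C),\qquad |M|\le A^CN^{1-1/q}\qquad\mbox{a.e. on }[-2,2].
\]
Let $0\le\zeta\le1$ be a fixed smooth function supported in $(-2,2)$ and
equal to one on $[-1,1]$. We multiply by $\zeta^q$, integrate by parts and
use H\"older's inequality:
\[
 \int\zeta^qN\,dt\le\exp(A^C)+q\int\zeta^{q-1}|\zeta'||M|\,dt
 \le\exp(A^C)+A^C\Big(\int\zeta^qN\,dt\Big)^{1-1/q}.
\]
The integral on the left is finite, so it is at most $\exp(A^C)$. This proves
Lemma \ref{key}.

\subsection{Smallness of the rescaled solution and return to the original
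variables.}

The next lemma is a quantitative Liouville theorem.

\begin{lemma}\label{liouville}
Let $\alpha>0$ and $K\ge2$. There is $\Gamma\in[2,K^{C(\alpha)}]$, depending
only on $K,\alpha,d,p$, with the following property. Let $U$ be a solution on
$[-4,0]$ such that $\|U(\tau)\|_q\le K$ for all $\tau$,
$\int_{-4}^0\|\nabla U\|_2^2\,d\tau\le K$, and
\begin{equation}\label{negl}
 \int_{\{\Gamma^{-1}\le|U(0)|\le\Gamma\}}|U(0)|^q\le\Gamma^{-q}.
\end{equation}
Then $\|U(\tau)\|_{p+1}\le\alpha$ for some $\tau\in[-4,0]$.
\end{lemma}

\begin{proof}
Given $y_0$, let $0\le\chi\le1$ be a smooth function equal to one for
$|y-y_0|\le\Gamma^{1/d}$, vanishing for $|y-y_0|\ge2\Gamma^{1/d}$, and with
$|\nabla\chi|\le C\Gamma^{-1/d}$. We separate the sets where $|U(0)|$ is less
than $\Gamma^{-1}$, between $\Gamma^{-1}$ and $\Gamma$, and greater than
$\Gamma$. This gives
\[
 \|\chi U(0)\|_2^2\le C\Gamma^{-1}+\Gamma^{-2}+\Gamma^{2-q}K^q .
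\]
By the first equation in (\ref{laws}),
\[
 \|\chi U(\tau)\|_2\le\|\chi U(0)\|_2
 +2\|\nabla\chi\|_\infty\int_{-4}^0\|\nabla U\|_2\,d\tau'
 \le K^C\Gamma^{-c}.
\]
Since $y_0$ is arbitrary,
$\|\varphi_h*U(\tau)\|_\infty\le h^{-d/2}K^C\Gamma^{-c}$ for $h\le1$. Choose
$\tau$ with $\|\nabla U(\tau)\|_2^2\le K$. By (\ref{moll}) and interpolation
between $L^q$ and $L^\infty$,
\[
 \|U(\tau)\|_{p+1}\le Ch^\kappa K^{1/2}
 +\big(h^{-d/2}K^C\Gamma^{-c}\big)^\kappa K^{1-\kappa}.
\]
It remains to take $1/h$, and then $\Gamma$, to be large powers of $K$.
\end{proof}

We now prove (\ref{apriori}). The estimate is scale invariant, so we assume
that $N(0)=1$. Then $|E|\le1$. Fix $t_0\in[0,T)$ and put $A=A(t_0)$. By
(\ref{GN}), $1=N(0)\le A^C\|\nabla u_0\|_2^2$. Thus it suffices to show that
\begin{equation}\label{goal}
 N(t_0)\le\exp\exp(A^C).
\end{equation}
If $t_0\le c_0$, this follows from Lemma \ref{stab}. Suppose that $t_0>c_0$.
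Fix $\alpha,\ell_0\in(0,1)$, depending only on $d$ and $p$, such that
\begin{equation}\label{l0}
 5\ell_0^2\le c_0,\qquad 2\ell_0^{2-2s}+2\alpha^{p+1}\le(c_0/4)^{1-s}.
\end{equation}
For $0<\ell\le\ell_0$, the rescaled solution $U_\ell$ of (\ref{resc}) is
defined on $[-5,0]$ and has energy at most $\ell^{2-2s}\le1$. Lemma
\ref{key}, applied on $[-5,-1]$, gives in the original variables
\[
 \int_{t_0-4\ell^2}^{t_0-2\ell^2}N(t)\,dt\le\exp(A^C)\,\ell^{2s}.
\]
We replace $\ell$ by $2^{-m/2}\ell$ and sum over $m\ge0$. Since $s>0$, there
is $K=\exp(A^C)\ge A$ such that
\[
 \int_{-4}^0\|\nabla U_\ell\|_2^2\,d\tau\le K
 \qquad\mbox{for all }0<\ell\le\ell_0 .
\]

Let $\Gamma\le\exp(A^C)$ be given by Lemma \ref{liouville}. By a change of
variables and Fubini's theorem,
\[
 \int_0^\infty\bigg(\int_{\{\Gamma^{-1}\le|U_\ell(0)|\le\Gamma\}}
 |U_\ell(0)|^q\,dy\bigg)\frac{d\ell}\ell
 =(p-1)\log\Gamma\;\|u(t_0)\|_q^q .
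\]
Hence $U_\ell$ satisfies (\ref{negl}) for some $\ell\le\ell_0$ with
\[
 \log(\ell_0/\ell)\le2(p-1)A^q\,\Gamma^q\log\Gamma\le\exp(A^C).
\]
For this $\ell$, Lemma \ref{liouville} provides $\tau\in[-4,0]$ with
$\|U_\ell(\tau)\|_{p+1}\le\alpha$. By (\ref{NE}) and (\ref{l0}), the length
scale of $U_\ell$ at time $\tau$ satisfies $c_0\lambda^2\ge4$. Lemma
\ref{stab} then bounds the size of $U_\ell(0)$ by a constant. In the original
variables,
\[
 N(t_0)\le C\ell^{2s-2}\le\exp\exp(A^C).
\]
This proves (\ref{goal}), and hence (\ref{apriori}).

If $T<\infty$, then $N$ is unbounded near $T$, so Lemma \ref{stab} gives
$T-t\ge c_0\lambda(t)^2$. By conservation of energy,
$k(t)\ge c(T-t)^{s-1}$ for $t$ near $T$. Combining this with (\ref{apriori}),
we obtain $A(t)\ge(\log\log\frac1{T-t})^c$ for $t$ near $T$. The statement
about $\dot H^s$ follows from the Sobolev embedding.

Finally, let $T=\infty$ and $E\le0$. By (\ref{GN}),
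$k\le V\le C\|u_0\|_2^{p+1-q}k^{q/2}$. Since $q>2$, $k(t)$ is bounded below
by a number $k_*>0$. We rescale $[0,t]$ to $[-2,2]$. The energy remains
nonpositive, and Lemma \ref{key} gives $k_*(t/4)^{1-s}\le\exp(A(t)^C)$. Thus
$A(t)\ge(\log t)^c$ for large $t$, and Theorem \ref{main} is proved.
\hfill$\Box$

\section*{Appendix I. Proof of Lemma \ref{trace}.}

Let $\psi_R=\log\varrho^\sharp$, so that $a=-R^2\psi_R$. This function is
smooth in $(x,R)$, and is bounded with bounded derivatives for $R$ in compact
subsets of $(0,\infty)$. The generator of the Poisson semigroup is
\[
 \mathcal LF(x)=\frac{c_d}2\int
 \frac{F(x+y)+F(x-y)-2F(x)}{|y|^{d+1}}\,dy .
\]
Thus $R\partial_R\varrho^\sharp
=R^2\Delta\varrho^\sharp+\eps R\mathcal L\varrho^\sharp$. We have
$\Delta\varrho^\sharp/\varrho^\sharp\ge\Delta\psi_R$. Since $e^z-1\ge z$, we
also have $\mathcal L\varrho^\sharp/\varrho^\sharp\ge\mathcal L\psi_R$. Hence
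$R\partial_R\psi_R\ge-\Delta a+\eps R\mathcal L\psi_R$, and
\begin{equation}\label{A1}
 R\partial_R\big(P_{\eps R}*\psi_R\big)
 \ge-(\Delta a)^\flat+2\eps R\,(\mathcal L\psi_R)^\flat .
\end{equation}
Since $B\ge0$, the second difference $\psi_R(x+y)+\psi_R(x-y)-2\psi_R(x)$ is
at least $-|y|^2/R^2$. We use this for $|y|\le R$. By (\ref{ker1}) and
(\ref{ker2}),
\begin{equation}\label{A2}
 \big|\psi_R(x+y)-\log(P_R*\varrho)(x)\big|
 \le C\log\frac1\eps+C\log\langle y/R\rangle ,
\end{equation}
which bounds the second difference for $|y|>R$. It follows that
$R\mathcal L\psi_R\ge-C\log(1/\eps)$. So (\ref{A1}) gives
\[
 b_R\le d+C\sqrt\eps+R\partial_R\big(P_{\eps R}*\psi_R\big).
\]
We integrate this over $[r,1]$ with respect to $dR/R$. At $R=1$, H\"older's
inequality gives $\varrho^\sharp\le1+C\|\rho\|_{q/2}\le CA^2$, so that
$P_\eps*\psi_1\le C\log A$. At $R=r$, (\ref{A2}) and
$\int P_{\eps r}(y)\log\langle y/r\rangle\,dy\le C$ give
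\[
 P_{\eps r}*\psi_r\ge\log(1+P_r*\rho)-C\log\frac1\eps .
\]
The lemma follows. \hfill$\Box$

\section*{Appendix II. Proof of Lemma \ref{square}.}

For $h>0$, put $\varrho_h=P_h*\varrho$, $J_h=P_h*J$ and
$Q(h)=\int|J_h|^2/\varrho_h$. As in (\ref{CS}), $0\le Q\le k$. Take
$h=\eps R/2$, so that $\varrho^\flat=P_h*\varrho_h$ and $J^\flat=P_h*J_h$.
Fix $x$, let $w$ be the constant vector $J^\flat(x)/\varrho^\flat(x)$, and
define
\[
 D_R(x)=\int P_h(x-y)\frac{|J_h(y)-w\varrho_h(y)|^2}{\varrho_h(y)}\,dy
 =\Big(P_h*\frac{|J_h|^2}{\varrho_h}\Big)(x)
 -\frac{|J^\flat(x)|^2}{\varrho^\flat(x)} .
\]
Then $\|D_R\|_1=Q(h)-Q(2h)\le k$. For $0<h_1<h_2$,
\[
 \int_{h_1}^{h_2}\big(Q(h)-Q(2h)\big)\frac{dh}h
 =\int_{h_1}^{2h_1}Q\,\frac{dh}h-\int_{h_2}^{2h_2}Q\,\frac{dh}h\le k\log2 .
\]
This proves the two integral bounds.

Next, write $W-w=Y/\varrho^\sharp$, where $Y=G_R*P_h*(J_h-w\varrho_h)$. For
$m=0,1,2$, (\ref{ker1}), (\ref{ker2}) and the Cauchy-Schwarz inequality give
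\[
 R^m|\nabla^mY(x)|\le\eps^{-C}\big(P_h*|J_h-w\varrho_h|\big)(x)
 \le\eps^{-C}\big(\varrho^\flat(x)D_R(x)\big)^{1/2}.
\]
By (\ref{ker3}), $R^m|\nabla^m(1/\varrho^\sharp)|\le\eps^{-C}/\varrho^\flat$.
The pointwise bound at $x$ now follows from the product rule. \hfill$\Box$

\section*{Appendix III. Proof of Lemma \ref{shape}.}

Since $N\ge4$ and $E\le1$, (\ref{NE}) gives $V\ge N/4$, and (\ref{r}) gives
$r\approx\lambda$. Put $\sigma=r^{-2/(p-1)}$. The definitions of $s$, $q$ and
$\kappa$ show that
\begin{equation}\label{A3}
 \sigma^2=r^{2s-d},\quad \sigma^q=r^{-d},\quad
 \sigma^{p+1-q}=r^{2s-2}\approx N,\quad
 r^\kappa N^{\frac12}\approx N^{\frac1{p+1}} .
\end{equation}
We also recall that $\|\nabla f\|_2^2\le N$.

(a) Let $h=\theta r$ with $0<\theta\le1$. By (\ref{moll}) and (\ref{A3}),
\[
 \|f-\varphi_h*f\|_{p+1}^{p+1}\le C\theta^{p+1-q}N .
\]
For $\theta'>0$, let $Z=\{P_r*\rho\ge\theta'\sigma^2\}$. Outside $Z$,
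\[
 (\varphi_h*f)^2\le\varphi_h*\rho\le C\theta^{-d}P_r*\rho
 \le C\theta^{-d}\theta'\sigma^2 .
\]
Since $\|\varphi_h*f\|_q\le A$, we obtain
\[
 \int_{\R^d\setminus Z}f^{p+1}\le C\theta^{p+1-q}N
 +C(\theta^{-d}\theta')^{\frac{p+1-q}2}A^qN .
\]
This is at most $\eta N$ if we take $\theta$ to be a large power of $\eta$,
and then $\theta'$ to be a large power of $\eta/A$.

(b) Let $f_*=\vartheta\sigma$ with $\vartheta=A^{-C}$. If the exponent is
large, then
\[
 \int_{\{f\le2f_*\}}f^{p+1}\le(2f_*)^{p+1-q}A^q\le N/8 .
\]
Put $\omega=(A/\vartheta)^{(p-1)/2}$. Then
$|\{g>0\}|\le A^qf_*^{-q}=L^d$. Also $L^{-2}=A^{1-p}f_*^{p-1}$, which gives
$L^{-2}g^2\le f^{p+1}$. By H\"older's inequality,
\[
 \|g\|_2^2\le A^2L^{d(1-2/q)}=A^2L^{2s}\le A^Cr^2N .
\]
Finally, $g\ge f/2$ on $\{f>2f_*\}$, so $\|g\|_{p+1}^{p+1}\ge cN$. By
(\ref{A3}) and (\ref{GN}),
\[
 c\,r^\kappa N^{\frac12}\le\|g\|_{p+1}
 \le C\|g\|_2^\kappa N^{\frac{1-\kappa}2},
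\]
which is the lower bound for $\|g\|_2$.

(c) Let $F\in H^1$ vanish outside a set of measure at most $L^d$. With the
unitary Fourier transform, $|\widehat F|^2\le CL^d\|F\|_2^2$. The cylinder
\[
 |\xi\cdot e|\le cL^{-1}n^{1-d},\qquad |\xi-(\xi\cdot e)e|\le cL^{-1}n
\]
has volume $Cc^dL^{-d}$. (For $d=1$ the second condition is void.) If $c$ is
small, it carries at most half of $\|\widehat F\|_2^2$. Estimating the
integral over its complement, we get
\begin{equation}\label{A4}
 \|F\|_2^2\le CL^2\big(n^{2d-2}\|\partial_eF\|_2^2
 +n^{-2}\|\nabla F\|_2^2\big).
\end{equation}
Given a point $z$, we take $F=\chi g$ with $\chi=P_{\eps R}(\cdot-z)^{1/2}$.
Then $\|F\|_2^2=(g^2)^\flat(z)$. Since $|\nabla\chi|\le C(\eps R)^{-1}\chi$,
\[
 \|\partial_eF\|_2^2\le2(|\partial_eg|^2)^\flat(z)
 +C(\eps R)^{-2}(g^2)^\flat(z),
\]
and the same holds with $\nabla$ in place of $\partial_e$. Substituting in
(\ref{A4}) and rearranging, we obtain (c) with some $c_1>0$. The inequality
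remains true if $c_1$ is decreased, so we may take $c_1\le\mu$.
\hfill$\Box$

\end{document}
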